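\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\hM}{\widehat M}
\newcommand{\hN}{\widehat N}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}

\title{Mapping class group actions on circle bundles over a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the circle bundle with Euler number $k$ over a closed surface $S_g$ of genus $g\ge24$. We prove that $\Homeo^+(X)\to\Mod(S_g)$ splits exactly when $|k|$ is $2g-2$ or $6g-6$, and that it splits over a finite-index subgroup exactly when $k$ divides $6g-6$. The same obstruction shows that no finite-index subgroup of $\Mod(X)$ lifts to $\Homeo^+(X)$, and that no finite-index subgroup of $\Mod(S_g)$ lifts to $\Homeo^+(S_g)$.
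\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g\ge2$, and let $X_g^k\to S_g$ be the oriented circle bundle with Euler number $k$. Write $\Homeo^+(X_g^k)$ for the group of orientation-preserving homeomorphisms that act trivially on the center of $\pi_1(X_g^k)$, and $\Mod(X_g^k)$ for its group of components. Chen and Tshishiku \cite{CT} compared the extension
\begin{equation}\label{eqn:SES}
1\to H^1(S_g;\Z)\to\Mod(X_g^k)\to\Mod(S_g)\to1
\end{equation}
with the Birman exact sequence. They showed that its class is $k$ times a class of order $2g-2$, so that it splits if and only if $2g-2$ divides $k$. Such a splitting is an action of $\Mod(S_g)$ on $X_g^k$ up to isotopy. They asked when there is an actual action.

\begin{question}[\cite{CT}, {\cite[Problem 1.1]{ACT}}]\label{q:main}
When does the surjection
\begin{equation}\label{eqn:Homeo}
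\Homeo^+(X_g^k)\to\Mod(S_g)
\end{equation}
have a section?
\end{question}

There is a classical section when $|k|=2g-2$, that is, for the unit tangent bundle $US_g$. Our main result answers Question \ref{q:main}, along with its finite-index version, for every $k$ and every $g\ge24$.

\begin{mainthm}\label{thm:main}
Let $g\ge24$ and $k\in\Z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map \eqref{eqn:Homeo} splits if and only if $|k|=2g-2$ or $|k|=6g-6$.
\item The map \eqref{eqn:Homeo} splits over some finite-index subgroup of $\Mod(S_g)$ if and only if $k$ divides $6g-6$. In particular, it does not when $k=0$.
\item The map $\Homeo^+(X_g^k)\to\Mod(X_g^k)$ does not split over any finite-index subgroup.
\end{enumerate}
The splittings in \textup{(a)} and \textup{(b)} exist for all $g\ge2$.
\end{mainthm}

Thus among the infinitely many values of $|k|$ for which \eqref{eqn:SES} splits, exactly two come from actions. For $g\ge24$, part (c) answers the question in \cite{ACT} of whether $\Homeo(US_g)\to\Mod(US_g)$ splits. We prove no non-splitting results for $g\le23$.

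The obstruction is not special to circle bundles. Let $M$ be a closed connected manifold, and let $p:M\to S_g$ be a continuous map that is surjective on $\pi_1$. A \emph{realization} of a subgroup $G<\Mod(S_g)$ on $(M,p)$ is a homomorphism $\rho:G\to\Homeo(M)$ such that $p\circ\rho(f)$ is homotopic to $f\circ p$ for each $f\in G$. We write $eu$ for the Euler class.

\begin{theorem}\label{thm:obstruction}
Let $g\ge24$ and $\dim M\le3$. If a finite-index subgroup of $\Mod(S_g)$ has a realization on $(M,p)$, then
\[3\,p^*eu(TS_g)=0\quad\text{in } H^2(M;\Z).\]
\end{theorem}

\p{Connection to Nielsen realization for surfaces}
Taking $M=S_g$ in Theorem \ref{thm:obstruction} gives the following.

\begin{corollary}\label{cor:surface}
For $g\ge24$, the map $\Homeo^+(S_g)\to\Mod(S_g)$ does not split over any finite-index subgroup.
\end{corollary}

Morita \cite{Morita} proved the analogous statement for diffeomorphisms in large genus. For homeomorphisms, the case of the whole group is due to Markovic \cite{Markovic} and Markovic--\v Sari\'c \cite{MS}, and Chen--Salter \cite{CS} gave a short proof. Those arguments rely on torsion. The finite-index problem is posed in \cite[Problem 1.1]{CM}, where Chen and Markovic rule out area-preserving realizations of the Torelli group.

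\p{Previous work and proof techniques}
The closest earlier result is due to Al Beaini, Chen and Tshishiku \cite{ACT}. They show that \eqref{eqn:Homeo} does not split if $g=4j-1$ and $k$ is divisible by $2q(2g-2)$ for an odd prime $q$ dividing $j$. Theorem \ref{thm:main} includes all of these cases except those with $g=11,19,23$. Their proof studies the fixed circle of a finite-order element. Our obstruction makes no use of finite-order mapping classes.

The action on $US_g$ comes from the action on ordered triples of points of $\partial\HH$; see \cite[\S1]{Souto}. The additional action in Theorem \ref{thm:main}(a) comes from unordered triples.

The proof of Theorem \ref{thm:obstruction} takes place in the $\pi_1(S_g)$-cover $\hM$ of $M$ and has three steps. First, to a half-plane bounded by a lift of a separating curve we attach a canonical closed ``half-space'' in $\hM$. This uses global shadowing in the style of Franks, Handel and Fathi \cite{Franks,Handel,Fathi}. The idea of applying shadowing to commuting maps of complementary subsurfaces is Markovic's \cite{Markovic}.

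Second, a band joining two subsurfaces determines an open slab in $\hM$, on which a multitwist acts like a translation. We show that the slabs of four pairwise crossing bands have no common point. Otherwise their intersection would be a $\Z^4$-cover of a closed manifold of dimension at most 3, and a determinant argument shows that this cover would have finite-dimensional homology. That is impossible; compare Milnor's study of infinite cyclic covers \cite{Milnor}.

Third, we rotate a band and record on which side of it a given point of $\hM$ lies. By the second step the side changes, roughly speaking, at most three times in a half-turn. As in the Sturm--Hurwitz theorem, the first and third Fourier coefficients of this record cannot both vanish. This is the source of the number 3. To choose the rotating bands continuously we use a connectivity theorem of Hatcher--Vogtmann \cite{HV}, together with the combinatorial model of a circle bundle used by Kontsevich \cite{Kontsevich}.

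\p{Section outline}
The splittings are constructed in \S\ref{sec:actions}. The three steps above occupy \S\ref{sec:half}, \S\ref{sec:bands} and \S\ref{sec:euler}, and the theorems are deduced in \S\ref{sec:proofs}.

\section{Actions on circle bundles}\label{sec:actions}

Throughout, we write $S=S_g=\HH/\Pi$, where $\Pi\cong\pi_1(S)$, and $d$ denotes hyperbolic distance. Fix a point $*\in S$ and a lift $\tilde*\in\HH$. By the Dehn--Nielsen--Baer theorem \cite[Ch.\ 8]{FM}, $\Mod(S,*)$ is the group $\Aut^+(\Pi)$ of orientation-preserving automorphisms of $\Pi$, and $\Aut^+(\Pi)/\Pi=\Mod(S)$. Each $\gamma\in\Aut^+(\Pi)$ is conjugation by a lift $\tilde f:\HH\to\HH$ of a homeomorphism of $S$; we say that $\tilde f$ \emph{represents} $\gamma$. The boundary values of these lifts define an orientation-preserving action of $\Aut^+(\Pi)$ on $\partial\HH$, and hence an action on the set of half-planes.

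In this section $g\ge2$. Reversing the orientation of the fibers identifies $X_g^k$ with $X_g^{-k}$, so the sign of $k$ plays no role.

\subsection{Triples of boundary points}

\begin{proposition}\label{prop:triples}
The map \eqref{eqn:Homeo} splits if $|k|=2g-2$ or $|k|=6g-6$.
\end{proposition}

\begin{proof}
Let $\Theta'$ be the space of positively ordered triples of distinct points of $\partial\HH$, and let $\Theta=\Theta'/(\Z/3)$ be the space of unordered triples. We identify $\Theta'$ with $U\HH$ by sending a triple to the unit vector at the center of its ideal triangle that points to the first vertex. Cyclic permutation becomes rotation of the fibers by $2\pi/3$. So $\Theta'/\Pi=US$, and $\Theta/\Pi=US/(\Z/3)$ is the circle bundle with Euler number $3(2-2g)$.

The group $\Aut^+(\Pi)$ acts on $\Theta'$ and $\Theta$ through the connected group $\Homeo^+(\partial\HH)$, so it preserves the orientation and the class of the fiber. The induced actions of $\Aut^+(\Pi)/\Pi$ on the two quotients are the required splittings.
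\end{proof}

\subsection{Fiberwise covers}

\begin{proposition}\label{prop:virtual}
If $k$ divides $6g-6$, then \eqref{eqn:Homeo} splits over a finite-index subgroup.
\end{proposition}

\begin{proof}
Let $Z=\Theta/\Pi$, and let $z\in\pi_1(Z)$ be the class of the fiber. The bundle $X=X_g^k$ is a fiberwise cover of $Z$ of degree $n=(6g-6)/|k|$, and $z^n\in\pi_1(X)$. Let $E$ be the group of all lifts of the action of $\Mod(S)$ to the universal cover of $Z$. Thus $E/\pi_1(Z)=\Mod(S)$ and $E/\langle z\rangle=\Aut^+(\Pi)$.

It is enough to find a finite-index subgroup $\Lambda<E$ with $\Lambda\cap\pi_1(Z)\subset\pi_1(X)$. Indeed, after shrinking $\Lambda$ we may assume that it normalizes $\pi_1(X)$. Then the finite-index subgroup $\Lambda/(\Lambda\cap\pi_1(Z))$ of $\Mod(S)$ acts on $X$ as required.

The lifts of the action on $\Theta'$ form a subgroup $E'<E$ of index 3. Projection to the first point is an equivariant homotopy equivalence $\Theta'\to\partial\HH$, so $E'$ is the group of lifts of the boundary action to $\R$. This is the mapping class group of a genus-$g$ surface with one boundary component, and $z^{\pm3}$ is the boundary twist \cite[\S5.5]{FM}. Hence $E'$ acts on the free group $\langle\alpha_1,\beta_1,\dots,\alpha_g,\beta_g\rangle$, with $z^{\pm3}$ acting as conjugation by $\prod[\alpha_i,\beta_i]$. Map this free group to a dihedral group by sending $\alpha_1$ to a rotation $r$ of order $4n$, sending $\beta_1$ to a reflection, and killing the other generators. The stabilizer $\Lambda_1<E'$ of this homomorphism has finite index. Since $r^{2j}$ is central only when $n$ divides $j$, we have $\Lambda_1\cap\langle z\rangle\subset\pi_1(X)$.

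Next choose a finite-index normal subgroup $K\lhd\Pi$ contained in the image of $\Lambda_1\cap\pi_1(X)$. Let $\Lambda_2<E$ be the stabilizer of the homomorphism $\Pi\to\Pi/[K,K]K^3$; it also has finite index. A nontrivial element of $\Pi/K$ acts nontrivially on $H_1(K;\Z/3)$ \cite[Thm.\ 6.9]{FM}, so $\Lambda_2\cap\pi_1(Z)$ maps into $K$. Therefore each element of $\Lambda_1\cap\Lambda_2\cap\pi_1(Z)$ is the product of an element of $\Lambda_1\cap\pi_1(X)$ and an element of $\Lambda_1\cap\langle z\rangle$. So we can take $\Lambda=\Lambda_1\cap\Lambda_2$.
\end{proof}

\section{Half-spaces associated to a realization}\label{sec:half}

From now on $g\ge24$. In this section and the next, we fix a realization of a finite-index subgroup $G<\Mod(S)$ on $(M,p)$.

\subsection{Lifting the action}

Let $\hM\to M$ be the pullback of $\HH\to S$ along $p$. It is a connected $\Pi$-cover, and $p$ lifts to a proper $\Pi$-equivariant map $u:\hM\to\HH$. Let $\Gamma$ be the group of all lifts to $\hM$ of the homeomorphisms in the realization. Since $\Pi$ has trivial center, conjugation on the deck group identifies $\Gamma$ with the preimage of $G$ in $\Aut^+(\Pi)$. If $\tilde f$ represents $\gamma\in\Gamma$, then
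\begin{equation}\label{eqn:bounded}
\sup_{x\in\hM}d\big(u(\gamma x),\tilde f(u(x))\big)<\infty,
\end{equation}
because this distance is a continuous $\Pi$-invariant function of $x$.

A closed half-plane $H\subset\HH$ is \emph{admissible} if $\partial H$ covers a simple closed geodesic that separates $S$ into two pieces of genus at least 2. Let $H^*$ be the opposite closed half-plane, and let $\Gamma_H$ be the stabilizer of $H$ in $\Gamma$. We say that a subset of $\hM$ \emph{stays near $H$} if its image under $u$ lies in a bounded neighborhood of $H$. Representatives $\tilde f$ are quasi-isometries, so by \eqref{eqn:bounded} a set $Y$ stays near $H$ if and only if $\gamma Y$ stays near $\gamma H$. Define
\[F(H)=\{x\in\hM:\ \Gamma_H\cdot x\text{ stays near }H\}.\]

\begin{proposition}\label{prop:half}
Let $H$ and $H'$ be admissible.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item $F(H)$ is closed, and $\gamma F(H)=F(\gamma H)$ for $\gamma\in\Gamma$.
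\item $F(H)$ stays near $H$.
\item $F(H)\cup F(H^*)=\hM$.
\item If $H\cap H'=\emptyset$ and the closed geodesics covered by $\partial H$ and $\partial H'$ are disjoint or equal, then $F(H)\cap F(H')=\emptyset$.
\item Suppose that $W<\Homeo(\hM)$ is normalized by $\Gamma$ and commutes with each element of $\Gamma$ that acts trivially on $H_1(S)$. Then $W$ preserves $F(H)$.
\end{enumerate}
\end{proposition}

Property (F5) is needed only for Theorem \ref{thm:main}(c).

\subsection{Shadowing}

Fix an admissible $H$. Its geodesic cuts $S$ into pieces $A$ and $B$, named so that the lift of $B$ adjacent to $\partial H$ lies in $H$. A homeomorphism supported in $A$ has a unique lift fixing $\partial H$ pointwise. Let $\Gamma_A$ be the group of elements of $\Gamma$ represented by such lifts, and define $\Gamma_B$ likewise. These two groups commute. The analogous subgroups of $\Aut^+(\Pi)$ generate the full stabilizer of $H$, so $\Gamma_A\Gamma_B$ has finite index in $\Gamma_H$.

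\begin{lemma}\label{lem:shadow}
There are an element $\phi\in\Gamma_A$ acting trivially on $H_1(S)$ and a continuous function $h:\hM\to[0,\infty)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $h$ is invariant under $\Gamma_B$, and under every homeomorphism that commutes with $\Pi$ and $\phi$.
\item $h$ is bounded on each set that stays near $H$.
\item If $h(x)>0$, then $h$ is unbounded on the $\langle\phi\rangle$-orbit of $x$.
\item $h^{-1}(0)$ stays near $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: two pseudometrics.} Take a closed surface $\bar A$ with the genus of $A$, and a pseudo-Anosov homeomorphism $\bar f$ of $\bar A$ that acts trivially on homology \cite[\S14.1]{FM}. After passing to a power, $\bar f$ fixes a nonsingular point $b$. Blow up $b$ to its circle of directions, and identify the result with $A$ minus a collar. This gives a map $q:S\to\bar A$ that collapses $B$ and the collar to $b$. Interpolating across the collar gives a homeomorphism $f$ of $S$, supported in $A$, with $qf=\bar fq$. Let $\tilde f$ be the lift that fixes $\partial H$ pointwise. After passing to a further power, $\tilde f$ represents an element $\phi\in\Gamma_A$.

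Let $\mu^\pm$ be the transverse measures of $\bar f$, and let $\lambda>1$ be its stretch factor. For $y,y'\in\HH$, let $d^\pm(y,y')$ be the infimum, over all paths from $y$ to $y'$, of the $\mu^\pm$-variation of the projected path in $\bar A$. These are continuous $\Pi$-invariant pseudometrics, so they are bounded on pairs at bounded hyperbolic distance. Label them so that $\tilde f^{\pm1}$ multiplies $d^\pm$ by $\lambda$. Lifts of homeomorphisms supported in $B$ preserve both. For subsets $Y,Y'\subset\HH$ put
\[D(Y,Y')=d^+(Y,Y')+d^-(Y,Y').\]

There is $\epsilon>0$ such that $D(\ell,\ell')\ge\epsilon$ for distinct boundary lines $\ell,\ell'$ of a lift of $A$. Indeed, $\ell$ and $\ell'$ correspond to distinct points over $b$ in the flat completion of the universal cover of $\bar A\setminus b$. The flat geodesic between these points minimizes both transverse measures. The sum of its two measures is at least its length, which is at least the radius of an embedded disk about $b$.

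Let $K,K'$ be $\Pi$-translates of $H$. A path entering $K'$ must first cross the lift of $A$ that is adjacent to $K'$. If $K'\subsetneq K$, then this lift lies in $K$. It follows that
\begin{align}
D(K,K')&\ge\epsilon&&\text{if }K\cap K'=\emptyset,\label{eqn:disjoint}\\
D(y,K')&\ge D(y,K)+\epsilon&&\text{if }K'\subsetneq K\text{ and }y\notin K.\label{eqn:nested}
\end{align}

\emph{Step 2: the function $h$.} For $K\in\Pi\cdot H$ define
\[h_K^\pm(x)=\lim_{n\to\infty}\lambda^{-n}\,d^\pm\big(u(\phi^{\pm n}x),\tilde f^{\pm n}K\big),\qquad h_K=h_K^++h_K^-.\]
By \eqref{eqn:bounded}, consecutive terms differ by $O(\lambda^{-n})$, uniformly in $x$ and $K$. So the limits exist, the family $\{h_K\}$ is equicontinuous, and there is a constant $C$ with
\begin{equation}\label{eqn:close}
|h_K(x)-D(u(x),K)|\le C\quad\text{for all $x$ and $K$}.
\end{equation}
We have $h_{\eta K}(\eta x)=h_K(x)$ for $\eta\in\Pi$. Applying the triangle inequality to each term gives
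\begin{equation}\label{eqn:triangle}
h_K+h_{K'}\ge D(K,K').
\end{equation}

Set $h=h_H$. Property (ii) follows from \eqref{eqn:close}. Property (iii) follows from $h_H^\pm(\phi^{\pm1}x)=\lambda h_H^\pm(x)$. If $\beta$ is one of the homeomorphisms in (i), then it commutes with $\phi$ and changes $d^\pm(u(\cdot),H)$ by a bounded amount. This error disappears in the limit, which proves (i).

\emph{Step 3: proof of \textup{(iv)}.} Fix $x_0\in\hM$ and a relatively compact neighborhood $O$ of $x_0$ on which $|h_K-h_K(x_0)|<\epsilon/2$ for every $K$. Consider those $K\in\Pi\cdot H$ such that $u(x_0)\notin K$ and $h_K$ vanishes somewhere on $O$. By \eqref{eqn:disjoint} and \eqref{eqn:triangle}, any two of them intersect. They have disjoint boundaries and miss a common point, so they are nested. By \eqref{eqn:nested} and \eqref{eqn:close}, there are only finitely many of them.

Consequently $d(u(x),K)$ is bounded over all pairs $(x,K)$ with $x\in O$ and $h_K(x)=0$. The $\Pi$-translates of finitely many such neighborhoods cover $\hM$, so (iv) follows by equivariance.
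\end{proof}

\subsection{Proof of Proposition \ref{prop:half}}

We first observe that
\begin{equation}\label{eqn:F}
F(H)=\{x: h=0\text{ on }\Gamma_H\cdot x\}=\{x:h=0\text{ on }\Gamma_A\cdot x\}.
\end{equation}
The first set lies in the second by (ii) and (iii), and the second lies in the third. If $x$ is in the third set, then $\Gamma_A\Gamma_B\cdot x$ stays near $H$ by (i) and (iv). The orbit $\Gamma_H\cdot x$ is a union of finitely many $\Gamma_H$-translates of this set, so $x\in F(H)$.

By \eqref{eqn:F}, the set $F(H)$ is closed and satisfies (F2). Equivariance is clear from the definition. In (F5), the group $W$ commutes with $\Pi$ and $\phi$, so it preserves $h^{-1}(0)$. Being normalized by $\Gamma$, it preserves every $\Gamma_H$-translate of $h^{-1}(0)$, and hence their intersection $F(H)$.

For (F3), let $h^*$ be the function that Lemma \ref{lem:shadow} gives for $H^*$; it is $\Gamma_A$-invariant. Suppose $x\notin F(H)\cup F(H^*)$. By \eqref{eqn:F} and (iii), we can choose $\alpha\in\Gamma_A$ and $\beta\in\Gamma_B$ so that
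\[h(\alpha\beta x)=h(\alpha x)\quad\text{and}\quad h^*(\alpha\beta x)=h^*(\beta x)\]
are both as large as we like. By (ii), the point $u(\alpha\beta x)$ then lies in neither $H$ nor $H^*$, a contradiction.

For (F4), cut $S$ along the geodesics covered by $\partial H$ and $\partial H'$. Let $R$ be the piece that has a lift $\widetilde R$ adjacent to $H$ from the outside. Then $H'$ lies behind a boundary line $\ell\ne\partial H$ of $\widetilde R$. Since $R$ is hyperbolic with at most two boundary components, it has positive genus, and so it supports a pseudo-Anosov mapping class that belongs to $G$. Let $\gamma\in\Gamma$ be a lift that preserves $\widetilde R$. A pseudo-Anosov has no periodic homotopy class of essential arcs, and only finitely many such classes have length below a given bound. Hence $d(\gamma^n\partial H,\gamma^n\ell)\to\infty$, and so $d(\gamma^nH,\gamma^nH')\to\infty$.

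On the other hand, $\gamma^nH$ and $\gamma^nH'$ are $\Pi$-translates of $H$ and $H'$. If $x\in F(H)\cap F(H')$, then (F1) and (F2) place $u(\gamma^nx)$ within a distance independent of $n$ of both half-planes. This is a contradiction. \qed

\section{Four crossing bands}\label{sec:bands}

The goal of this section is Proposition \ref{prop:four}. It is the only place where the dimension of $M$ is used.

\subsection{Petals and flowers}

A \emph{petal} is a compact subsurface $A\subset S$ of genus 1, 2 or 3 whose boundary is a single curve passing through $*$, possibly with a corner there. Petals are considered up to isotopy fixing $*$. A \emph{handle} is a petal of genus 1. A \emph{flower} is a finite collection of petals that pairwise meet only at $*$. The orientation at $*$ orders the petals of a flower cyclically, and we always list them in this order.

The lift of $\partial A$ through $\tilde*$ bounds a region containing the lift of $A$ at $\tilde*$. Let $I(A)\subset\partial\HH$ be the closed arc at infinity of this region, and let $H(A)$ be the half-plane that it spans. These are $\Aut^+(\Pi)$-equivariant, and $A'\subset A$ implies $I(A')\subset I(A)$. Pushing the petals of a flower off $*$ makes them disjoint, with pairwise non-isotopic boundaries. Hence \emph{the arcs $I(A)$ of a flower are disjoint and have the same cyclic order as the petals}, and the corresponding closed geodesics are disjoint.

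If $(a,b)$ is a flower of handles, let $a+b$ be the genus-2 petal formed by $a$, $b$ and a small sector at $*$ that runs in the positive direction from $a$ to $b$. Put
\[F(a,b)=F\big(H(a+b)\big),\qquad F^*(a,b)=F\big(H(a+b)^*\big).\]
The half-planes $H(a+b)^*$ and $H(b+a)^*$ are cut off by boundary lines of one lift of a regular neighborhood of $a\cup b$. These lines are distinct, because the short arc through $*$ that joins them separates $a$ from $b$ and so is essential. Thus the two half-planes are disjoint, and (F4) and (F3) give
\begin{equation}\label{eqn:cover}
F^*(a,b)\cap F^*(b,a)=\emptyset,\qquad F(a,b)\cup F(b,a)=\hM.
\end{equation}
If $(a,a',b',b)$ is a flower of handles, then $(a'+b',b+a)$ is a flower. So (F4) and \eqref{eqn:cover} give
\begin{equation}\label{eqn:monotone}
F(a',b')\ \subset\ \hM\setminus F(b,a)\ \subset\ F(a,b).
\end{equation}

We will use the following theorem twice. Let $\Sigma$ be a compact connected oriented surface, and let $J\subset\partial\Sigma$ be a nonempty finite union of disjoint open intervals. A \emph{tethered torus} is a one-holed torus in the interior of $\Sigma$, together with an arc outside it that joins its boundary to $J$.

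\begin{theorem}[Hatcher--Vogtmann \cite{HV}; see {\cite[Thm.\ D]{Putman}}]\label{thm:HV}
Suppose $\Sigma$ has genus $m$. The simplicial complex whose simplices are the sets of isotopy classes of tethered tori that can be realized disjointly is $(m-3)/2$-connected.
\end{theorem}

In \cite{Putman} the tori are parametrized. Our complex is a retract of that one, as one sees by choosing a parametrization for each vertex.

\subsection{The slab of a band}

Let $A$ be a petal of genus 3. A \emph{handle in $A$} is a handle contained in $\operatorname{int}(A)\cup\{*\}$. Equivalently, it is a torus in $A$ tethered to a small interval about $*$. For handles in $A$, write $a\to a'$ if they can be drawn in $A$ so that they meet only at $*$, with $a$ before $a'$ in the corner of $A$.

Suppose $a\to a'$. If we reroute the tether of $a$ so that it leaves $*$ after $a'$ and first runs once around $\partial A$, it remains disjoint from $a'$. So, for the appropriate choice of sign of the boundary twist $T_A\in\Mod(A)$,
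\begin{equation}\label{eqn:rotate}
a\to a'\quad\text{implies}\quad a'\to T_Aa.
\end{equation}

\begin{lemma}\label{lem:path}
Let $a,a'$ be handles in $A$. For all large $n$ there is a directed path $a\to\dots\to T_A^na'$ of length exactly $\lfloor5n/2\rfloor$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:HV} with $m=3$, there is an undirected path from $a$ to $a'$. Using \eqref{eqn:rotate} on each edge that points backwards, we obtain a directed path, say of length $l$, from $a$ to some $T_A^ja'$. The handle $a'$ is the first of three disjoint handles in $A$, so \eqref{eqn:rotate} also gives directed paths of lengths 2 and 3 from $a'$ to $T_Aa'$. Concatenating translates of these, we get paths from $a$ to $T_A^na'$ of every length between $l+2(n-j)$ and $l+3(n-j)$.
\end{proof}

A \emph{band} is a flower $(A,B)$ of two genus-3 petals. Its \emph{slab} is
\[V(A,B)=\bigcup F(a,b)\cap F(b',a'),\]
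where the union is over all handles $a,a'$ in $A$ and $b,b'$ in $B$. Extending mapping classes by the identity, we regard $\tau=T_AT_B^{-1}$ as an element of $\Mod(S,*)$.

\begin{lemma}\label{lem:slab}
Fix handles $a$ in $A$ and $b$ in $B$, and put $P=F(a,b)$ and $Q=F(b,a)$. Let $t\in\Gamma$ be a sufficiently large positive power of $\tau$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V=V(A,B)$ is open.
\item The formula $\nu(x)=\max\{j:x\in t^jP\}$ defines a locally bounded function $\nu:V\to\Z$ with $\nu(tx)=\nu(x)+1$.
\item $\nu^{-1}(0)\subset P\cap tQ\subset V$, and $u(P\cap tQ)$ accumulates in $\partial\HH$ only on $I(A)\cup I(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that for any handles $a',a''$ in $A$ and $b',b''$ in $B$,
\begin{equation}\label{eqn:pass}
F(\tau^na',\tau^nb')\cap F(b'',a'')=\emptyset\quad\text{for all large }n.
\end{equation}
Indeed, Lemma \ref{lem:path} gives paths of a common length
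\[a''=a_0\to\dots\to a_l=T_A^na',\qquad T_B^{-n}b'=b_l\to\dots\to b_0=b''.\]
Each $(a_j,a_{j+1},b_{j+1},b_j)$ is a flower. By \eqref{eqn:monotone}, $F(a_l,b_l)\subset F(a_1,b_1)\subset\hM\setminus F(b_0,a_0)$, which is the claim.

In particular $tP\subset\hM\setminus Q\subset\operatorname{int}P$. Moreover,
\[V=\bigcup_{j\in\Z}t^jP\ \setminus\ \bigcap_{j\in\Z}t^jP.\]
For if $x\in V$, then \eqref{eqn:pass} shows that $t^nx\notin Q$ and $x\notin t^nP$ for large $n$. Conversely, $t^iP\setminus t^jP\subset t^iP\cap t^jQ\subset V$. Since $P$ is closed and $tP\subset\operatorname{int}P$, this proves (i), (ii) and the inclusions in (iii).

For the last assertion, choose handles $a_-\to a$ in $A$ and $b\to b_+$ in $B$. Then $(a_-,a+b,b_+)$ is a flower, so $I(a+b)$ misses the gap that runs from $I(B)$ to $I(A)$. In the same way $I(tb+ta)$ misses the gap from $I(A)$ to $I(B)$. Now apply (F2).
\end{proof}

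\subsection{A dimension count}

\begin{lemma}\label{lem:dimension}
Let a group $\Delta$ act on a manifold $Y$ without boundary, of dimension at most $3$. Suppose that $t_1,\dots,t_4\in[\Delta,\Delta]$ are central in $\Delta$ and define a free, proper, cocompact action of $\Z^4$ on $Y$. Then $Y$ is empty.
\end{lemma}

\begin{proof}
We use homology with coefficients in $\mathbb F_2$, and set $R=\mathbb F_2[t_1^{\pm1},\dots,t_4^{\pm1}]$. The closed manifold $Y/\Z^4$ has a finite triangulation, so $H_*(Y)$ is a finitely generated $R$-module. The group $\Delta$ acts on it $R$-linearly.

Let $\mathfrak p$ be a prime in the support of $H_*(Y)$, and let $\kappa$ be the fraction field of $R/\mathfrak p$. Then $H_*(Y)\otimes_R\kappa$ is a representation of $\Delta$ of finite dimension $m>0$, on which $t_i$ acts as a scalar. Since $t_i\in[\Delta,\Delta]$, taking determinants gives $t_i^m=1$ in $\kappa$. Thus $R/\mathfrak p$ is finite. The module $H_*(Y)$ has a finite filtration with quotients of this form, so it is finite.

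Hence some finite-index subgroup $\Lambda\cong\Z^4$ of $\Z^4$ acts trivially on $H_*(Y)$. Suppose $Y\ne\emptyset$, and let $j\ge0$ be maximal with $H_j(Y)\ne0$. In the spectral sequence of the cover $Y\to Y/\Lambda$, the corner term $H_4(\Lambda;H_j(Y))\cong H_j(Y)$ survives. So $H_{4+j}(Y/\Lambda)\ne0$, contrary to $\dim Y\le3$.
\end{proof}

\begin{proposition}\label{prop:four}
Suppose $\dim M\le3$. For every flower $(A_1,\dots,A_4,B_1,\dots,B_4)$ of genus-$3$ petals,
\begin{equation}\label{eqn:four}
V(A_1,B_1)\cap\dots\cap V(A_4,B_4)=\emptyset.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y$ be the intersection. It is open in $\hM$. For each of the eight petals $A$, let $\Delta_A$ be the intersection of $\Gamma$ with the image of $\Mod(A)\to\Mod(S,*)$. These eight groups commute; let $\Delta$ be the group that they generate. The groups $\Delta_{A_i}$ and $\Delta_{B_i}$ permute the sets $F(a,b)$, and also the sets $F(b,a)$, with $a$ in $A_i$ and $b$ in $B_i$. The other six groups fix the petals $a+b$ and $b+a$, so they preserve each of these sets. Thus $\Delta$ preserves $Y$.

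Some positive power of $T_A$ lies in $[\Delta_A,\Delta_A]$. To see this, recall that $\Mod(A)$ contains the disk-pushing subgroup $\pi_1(US_3)$, whose fiber class is $T_A^{\pm1}$ \cite[\S4.2.5]{FM}. A finite-index subgroup of $\pi_1(US_3)$ is the fundamental group of a circle bundle with nonzero Euler number, and the fiber of such a bundle is torsion in $H_1$.

We can therefore apply Lemma \ref{lem:slab} to each band $(A_i,B_i)$ with a power $t_i$ that lies in $[\Delta,\Delta]$. Each $t_i$ is central in $\Delta$. Let $P_i,Q_i,\nu_i$ be as in that lemma. The map $(\nu_1,\dots,\nu_4):Y\to\Z^4$ is locally bounded and $\Z^4$-equivariant, so $\Z^4$ acts freely and properly on $Y$. Every orbit meets
\[Y_0=\bigcap_i(P_i\cap t_iQ_i)\subset Y.\]
The sets $I(A_i)\cup I(B_i)$ are disjoint, so $u(Y_0)$ is bounded by Lemma \ref{lem:slab}(iii). Since $Y_0$ is closed in $\hM$ and $u$ is proper, $Y_0$ is compact. Now Lemma \ref{lem:dimension} shows that $Y=\emptyset$.
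\end{proof}

\section{Euler class computation}\label{sec:euler}

We now convert \eqref{eqn:four} into a statement about cohomology. For use in Theorem \ref{thm:main}(c), we do this without assuming an action or a bound on the dimension.

\begin{proposition}\label{prop:euler}
Let $N$ be a closed connected manifold, let $p:N\to S$ be surjective on $\pi_1$, and let $u:\hN\to\HH$ be the lift of $p$ to the $\Pi$-cover. Suppose that closed sets $F(H)\subset\hN$ are assigned $\Pi$-equivariantly to the admissible half-planes, and that they satisfy \textup{(F2)}, \textup{(F3)}, \textup{(F4)} and \eqref{eqn:four}. Then $3\,p^*eu(TS)=0$.
\end{proposition}

\subsection{A family of flowers}

\begin{lemma}\label{lem:weights}
There is a locally finite partition of unity $\{w_a\}$ on $\HH$, indexed by handles, such that $w_a\le1/17$, such that $w_{\eta a}(\eta y)=w_a(y)$ for $\eta\in\Pi$, and such that $\{a:w_a(y)>0\}$ is a flower for every $y$.
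\end{lemma}

\begin{proof}
Let $\mathcal T$ be the simplicial complex of flowers of handles. We first check that it is simply connected. Blow up $*$ to a boundary circle, and let $\mathcal T'$ be the complex of tori tethered to one interval of this circle. It is simply connected by Theorem \ref{thm:HV}. Thickening tethers and blowing down gives a simplicial map $\mathcal T'\to\mathcal T$ that is onto on edges. The fiber over a vertex is an orbit of the boundary twist $T$. As in \eqref{eqn:rotate}, each vertex $v$ is joined to $Tv$ by a path $v,v',Tv$, and the image of this path is an edge followed by its reverse. So every edge loop in $\mathcal T$ is homotopic to the image of a loop in $\mathcal T'$.

The complement of a flower of $r\le16$ handles is a surface of genus $g-r\ge5$ with $r$ corners at $*$. The link of the flower in $\mathcal T$ is the complex of tori tethered to these corners, so it is simply connected by Theorem \ref{thm:HV}.

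Let $\mathcal T_r$ be the subcomplex of the barycentric subdivision of $\mathcal T$ spanned by flowers with at least $r$ handles. Then $\mathcal T_r$ is obtained from $\mathcal T_{r+1}$ by coning off a copy of the link of each flower with $r$ handles. For $r\le16$ this changes neither $\pi_0$ nor $\pi_1$. So $\mathcal T_{17}$ is simply connected.

Since $\HH$ is a free 2-dimensional $\Pi$-complex, there is a continuous $\Pi$-equivariant map $\HH\to\mathcal T_{17}$. Let $w_a$ be its barycentric coordinates in $\mathcal T$.
\end{proof}

\subsection{Functions with few sign changes}

Set $\delta=\pi/8$. Let $\sigma:\R\to[-1,1]$ be measurable, with $\sigma(\theta+\pi)=-\sigma(\theta)$. Call $\theta$ \emph{regular} if it has a neighborhood on which $\sigma=1$ almost everywhere or $\sigma=-1$ almost everywhere, and \emph{singular} otherwise. The singular set is closed, $\pi$-periodic and nonempty.

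\begin{lemma}\label{lem:fourier}
Suppose that no four singular points have pairwise distances at least $\delta$ in $\R/\pi\Z$. Then the integrals $\int_0^{2\pi}\sigma(\theta)e^{ij\theta}\,d\theta$ for $j=1,3$ are not both zero.
\end{lemma}

\begin{proof}
For a singular point $z$, let $z^+$ be the least singular point in $[z+\delta,\infty)$. If every interval of regular points had length less than $\delta$, then we would always have $z^+<z+2\delta$, and $z,z^+,z^{++},z^{+++}$ would violate the hypothesis. So there is a singular point $z_1$ such that $(z_1-\delta,z_1)$ is regular. Put $z_{i+1}=z_i^+$. The points $z_i$ below $z_1+\pi$ have pairwise distances at least $\delta$ modulo $\pi$, so there are at most three of them. Modulo $\pi$, the corresponding intervals $[z_i,z_i+\delta)$ are disjoint, and their union $\Omega$ contains the singular set.

Choose $\sigma_0:\R\to\{\pm1\}$ with $\sigma_0(\theta+\pi)=-\sigma_0(\theta)$ that agrees almost everywhere with $\sigma$ outside $\Omega$ and jumps only at midpoints of these intervals. Modulo $\pi$ the number of jumps $\theta_i$ is odd, so it is one or three. Let $P(\theta)=\pm\prod_i\sin(\theta-\theta_i)$, with the sign chosen so that $\sigma_0P=|P|$. Then $P$ is a linear combination of $e^{\pm i\theta}$ and $e^{\pm3i\theta}$, the product $\sigma P$ is $\pi$-periodic, and
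\[\int_0^\pi\sigma P\ \ge\ \int_0^\pi|P|-2\int_\Omega|P|.\]
An interval centered at a jump contributes at most $\delta^2/4$ to $\int_\Omega|P|$. With one jump, the right side is at least $2-2(\delta^2/4+2\delta)>0$. With three jumps, the coefficient of $e^{3i\theta}$ in $P$ has modulus $1/8$, so $\int_0^\pi|P|\ge\pi/8=\delta$, and the right side is at least $\delta-\frac32\delta^2>0$. Since $\sigma$ is real, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:euler}}

\emph{Step 1: a line bundle.} Take $\{w_a\}$ from Lemma \ref{lem:weights}. For $y\in\HH$, form an oriented circle $C_y$ of length $2\pi$ by joining closed intervals $C_y(a)$ of lengths $2\pi w_a(y)$ in the cyclic order of the flower at $y$. Each interval has length at most $2\pi/17<\delta$. These circles form a $\Pi$-equivariant principal circle bundle over $\HH$, trivialized over $\{w_a>0\}$ by the initial point of $C_y(a)$. Let $L$ be the associated complex line bundle. We write $e^{i\theta}\in L_y$ for the unit vector given by $\theta\in C_y$.

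Define $\psi_y:\partial\HH\to C_y$ by mapping each $I(a)$ onto $C_y(a)$, proportionally to visual measure from $y$, and collapsing the gaps between these arcs. This is a continuous, equivariant family of degree-one maps.

\medskip
\emph{Step 2: two sections.} Fix a $\Pi$-invariant metric on $\hN$. For a flower of handles $(a,b)$, the closed sets $F^*(a,b)$ and $F^*(b,a)$ are disjoint by \eqref{eqn:cover}, and they are nonempty by (F2) and (F3). Put
\[s_{ab}(x)=\frac{\dist(x,F^*(a,b))-\dist(x,F^*(b,a))}{\dist(x,F^*(a,b))+\dist(x,F^*(b,a))}\in[-1,1].\]
Then $s_{ba}=-s_{ab}$, and (F3) gives
\begin{equation}\label{eqn:sign}
s_{ab}(x)\ne-1\ \Longrightarrow\ x\in F(a,b),\qquad s_{ab}(x)\ne1\ \Longrightarrow\ x\in F(b,a).
\end{equation}
For $(y,x)\in\HH\times\hN$, define a step function on $C_y$, away from finitely many points, by
\[\sigma_{y,x}(\theta)=s_{ab}(x)\quad\text{if }\theta\in C_y(a)\text{ and }\theta+\pi\in C_y(b).\]
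It satisfies $\sigma_{y,x}(\theta+\pi)=-\sigma_{y,x}(\theta)$, and in each local trivialization it varies continuously in $L^1$. For $j=1,3$ put
\[\Phi_j(y,x)=\int_{C_y}\sigma_{y,x}(\theta)\,(e^{i\theta})^{\otimes j}\,d\theta\ \in L_y^{\otimes j}.\]
By equivariance, $L$ descends to $E=(\HH\times\hN)/\Pi$, and $\Phi_j$ descends to a continuous section of $L^{\otimes j}$ over $E$. The exponential map at $u(x)$ identifies $E\to N$ with the plane bundle $p^*TS$. Let $E_R\subset E$ be the disk bundle $\{d(y,u(x))\le R\}$.

\medskip
\emph{Step 3: $\Phi_1$ and $\Phi_3$ have no common zero.} Suppose that both vanish at $(y,x)$. By Lemma \ref{lem:fourier}, $\sigma_{y,x}$ has singular points
\[\theta_1<\dots<\theta_4<\theta_1+\pi<\dots<\theta_4+\pi\]
with pairwise distances at least $\delta$ in $C_y$. To each of these eight points associate the one or two consecutive handles whose intervals contain it. No handle is associated to two points.

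Discard all other handles. The complement of those that remain is connected and $g\ge24$, so we can insert new handles until each of the eight groups consists of three consecutive handles. Merging each group gives a flower $(A_1,\dots,A_4,B_1,\dots,B_4)$ of genus-3 petals, where $A_i$ contains the handles at $\theta_i$ and $B_i$ contains those at $\theta_i+\pi$.

Since $\theta_i$ is singular, there are handles $a,a'$ at $\theta_i$ and $b,b'$ at $\theta_i+\pi$ with $s_{ab}(x)\ne-1$ and $s_{a'b'}(x)\ne1$. By \eqref{eqn:sign}, $x\in V(A_i,B_i)$. This holds for all four values of $i$, contradicting \eqref{eqn:four}.

\medskip
\emph{Step 4: for large $R$, the section $\Phi_1$ has no zero on $\partial E_R$, and it has winding number $\pm1$ around each fiber disk.} Suppose $d(y,u(x))=R$. Let $\xi\in\partial\HH$ be the endpoint of the ray from $y$ through $u(x)$, and put $\theta_0=\psi_y(\xi)$. By equivariance we may assume that $y$ lies in a fixed compact set, so that only finitely many handles occur.

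Choose consecutive handles $a_1,a_2$ of the flower at $y$ such that $\xi$ lies in the closed arc $J$ from the initial point of $I(a_1)$ to that of $I(a_2)$. Then $\theta_0\in C_y(a_1)$. If $(a,a_1,a_2,b)$ is part of the flower at $y$, then $(a_1,a_2,b+a)$ is a flower, so $I(b+a)$ is disjoint from $J$. Therefore $d(u(x),H(b+a))\to\infty$ as $R\to\infty$, uniformly in all choices. For large $R$, (F2) and \eqref{eqn:sign} give $s_{ab}(x)=1$.

It follows that $\sigma_{y,x}(\theta)$ is the sign of $\sin(\theta_0-\theta)$, unless $\theta$ or $\theta+\pi$ lies in $C_y(a_1)\cup C_y(a_2)$. This arc has length less than $2\delta$, so
\[\int_{C_y}\sigma_{y,x}(\theta)\sin(\theta_0-\theta)\,d\theta\ \ge\ 2(2-4\delta)>0.\]
Thus $\Phi_1/e^{i\theta_0}$ has negative imaginary part. So on $\partial E_R$, the section $\Phi_1$ is homotopic to $e^{i\theta_0}$ through nowhere-zero sections.

Now fix $x$, and let $y$ go once around the circle of radius $R$ about $u(x)$. Then $\xi$ goes once around $\partial\HH$. In a trivialization of $L$ over $\HH$, the map $(y,\xi)\mapsto\psi_y(\xi)$ is a homotopy equivalence $\HH\times\partial\HH\to S^1$. So the winding number is $\pm1$.

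\medskip
\emph{Step 5: conclusion.} Let $U\in H^2(E_R,\partial E_R;\Z)$ be the Euler class of $L$ relative to the section $\Phi_1|_{\partial E_R}$. By Step 4, $U$ is the Thom class of $p^*TS$ up to sign. Hence $eu(L)=\pm p^*eu(TS)$ in $H^2(E_R;\Z)=H^2(N;\Z)$.

On $\partial E_R$, the sections $(\Phi_1,\Phi_3)$ and $(\Phi_1,0)$ of $L\oplus L^{\otimes3}$ are homotopic through nowhere-zero sections, so they define the same relative Euler class. For the first section this class is zero, by Step 3. For the second it is $U\smile eu(L^{\otimes3})=U\smile3\,eu(L)$. The Thom isomorphism gives $3\,p^*eu(TS)=0$. \qed

\subsection{Proofs of Theorems \ref{thm:obstruction} and \ref{thm:main}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
By Propositions \ref{prop:half} and \ref{prop:four}, Proposition \ref{prop:euler} applies with $N=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
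Write $X=X_g^k$, and let $p:X\to S$ be the projection. The splittings in (a) and (b) are given by Propositions \ref{prop:triples} and \ref{prop:virtual}.

Conversely, a section of \eqref{eqn:Homeo} over a finite-index subgroup is a realization on $(X,p)$. By the Gysin sequence, the kernel of $p^*$ on $H^2(S;\Z)=\Z$ is $k\Z$. So Theorem \ref{thm:obstruction} says that $k$ divides $6g-6$, which proves (b). If the section is defined on all of $\Mod(S)$, then \eqref{eqn:SES} splits, and so $2g-2$ divides $k$ by \cite[Cor.\ 1.3]{CT}. This proves (a).

For (c), suppose that a finite-index subgroup $G^+<\Mod(X)$ lifts to $\Homeo^+(X)$, and identify it with its lift. The class of \eqref{eqn:SES} is killed by $2g-2$ \cite[Prop.\ 4.1]{CT}. It is therefore the Bockstein of a crossed homomorphism from $\Mod(S)$ to the finite module $H^1(S;\Z/(2g-2))$. Such a crossed homomorphism vanishes on a finite-index subgroup. So \eqref{eqn:SES} has a section over a finite-index subgroup $G<\Mod(S)$, and after shrinking $G$ this section takes values in $G^+$. This is a realization of $G$ on $(X,p)$. Let $\Gamma$ and $F(H)\subset\widehat X$ be as in \S\ref{sec:half}.

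Each $v\in G^+\cap H^1(S;\Z)$ has a unique lift $\hat v$ to $\widehat X$ that commutes with $\Pi$. By uniqueness, $\gamma\hat v\gamma^{-1}=\widehat{\gamma\cdot v}$ for $\gamma\in\Gamma$. So the group of these lifts satisfies the hypothesis of (F5), and it preserves every $F(H)$.

Fix such a $v\ne0$, and let $N$ be its mapping torus. The mapping torus $\hN$ of $\hat v$ is a $\Pi$-cover of $N$, classified by a map $p_N:N\to S$ that extends $p$. The mapping tori of the restrictions $\hat v|_{F(H)}$ are closed subsets of $\hN$, and they inherit the hypotheses of Proposition \ref{prop:euler}. For (F2), note that the lift of $p_N$ to $\widehat X\times[0,1]$ is at bounded distance from $u$, by cocompactness. Therefore $3\,p_N^*eu(TS)=0$.

On the other hand, $N$ is aspherical. Its fundamental group is a central extension of $\Pi\times\Z$ by $\Z$, with class
\[(k,\pm v)\in H^2(S;\Z)\oplus H^1(S;\Z)=H^2(\Pi\times\Z;\Z).\]
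By the five-term exact sequence, this class generates the kernel of $H^2(\Pi\times\Z;\Z)\to H^2(N;\Z)$. Since $v\ne0$, the class $3\,eu(TS)=(6-6g,0)$ is not a multiple of it. This contradiction proves (c).
\end{proof}

\end{document}
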